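# A universal exponent for maximum agreement subtrees of Galton–Watson trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pittel proved that a maximum agreement subtree of two independent critical Galton–Watson trees with $n$ randomly labelled leaves has size $O(n^{1/2})$. Under his hypotheses, we show that the size is $n^{\beta+o(1)}$, where $\beta$ does not depend on the offspring laws, and that $\beta<0.499$. Even for uniform binary trees, the exponent was not known to exist, and the best upper bound was $n^{1/2-10^{-338}}$.

## 1. Introduction

Unless stated otherwise, trees are finite and rooted, and every non-leaf vertex has at least two children. For a set $S$ of leaf labels, $T|S$ is the subtree spanned by these leaves, rooted at their lowest common ancestor, with vertices of out-degree one suppressed. A set $S$ of labels common to $T$ and $T'$ is an *agreement set* if $T|S=T'|S$ as unordered leaf-labelled trees. The largest size of an agreement set is $\operatorname{mast}(T,T')$.

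Call an offspring law $p$ *admissible* if it satisfies the hypotheses of Pittel [10]:

- $p_1=0$, $\sum_j jp_j=1$ and $\gcd\{j\ge1:p_{j+1}>0\}=1$;
- $P(s)=\sum_jp_js^j$ has radius of convergence greater than 1.

Let $T_n$ be the Galton–Watson tree with law $p$, conditioned to have $n$ leaves and labelled uniformly by $[n]$. For $p_0=p_2=1/2$, forgetting the order of children gives the uniform rooted binary tree $U_n$.

### Previous results

For general admissible laws, the best bound I know of is Pittel's $O(n^{1/2})$ [10].

For uniform binary trees, Bryant, McKenzie and Steel [4] proved the upper bound $O(n^{1/2})$. Budzinski and Sénizergues [5] improved it to $n^{1/2-\varepsilon}$ with $\varepsilon=10^{-338}$. They remark that they do not expect their strategy to reach a value such as $10^{-6}$.

Lower bounds on the expectation in the uniform case, with exponents $1/8$, $0.366$ and $0.4464$, are due respectively to Bernstein et al. [3], Aldous [2] and Khezeli [7]. Aldous [2, §1] expected a growth exponent to exist, but noted that he saw no method for proving this.

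### The new result

**Theorem.** *There is an absolute constant $\beta$, with $0.4464\le\beta<0.499$, for which the following holds. Let $T_n,T'_n$ be independent, with possibly different admissible offspring laws. For all $\varepsilon,A>0$,*
$$
\mathbb P\big(n^{\beta-\varepsilon}\le \operatorname{mast}(T_n,T_n')\le n^{\beta+\varepsilon}\big)=1-O(n^{-A}).
$$
*In particular, $\mathbb E[\operatorname{mast}(T_n,T_n')^r]=n^{r\beta+o(1)}$ for every fixed $r>0$. The same statements, with the same $\beta$, hold for uniform unrooted binary trees.*

Three things are new: the existence of $\beta$, with concentration (§3); its universality (§4); and the bound $\beta<0.499$ (§5). The number $0.4464$ is Khezeli's, and universality extends his bound to all admissible laws. We do not determine the value of $\beta$.

In his computations Pittel also requires induced subtrees to preserve the order of children and the out-degrees. This can only shrink agreement sets, so the upper bound $n^{0.499}$ applies to that version too. The two-sided statement concerns the standard definition above.

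**Sources of ideas.** That independent trees mismatch at every scale along a typical branch is the guiding idea of [5]. Our way of quantifying it is different. Dirichlet decompositions were used for this problem in [2, 5, 7]. Lemma 1 resembles the blob decomposition of [9], and Lemma 4 is related to Pittel's generating-function computation. Supermultiplicativity was used to obtain an exponent for a related problem in [1].

### Conventions and quoted facts

Put $\Lambda=(\log n)^{11}$, with $n$ large. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(n^{-A})$ for every $A$, uniformly in the tree and sample sizes under discussion. Polynomially many such events hold simultaneously w.o.p. Constants $c,C>0$ may depend on the offspring laws.

For $m,m'\le n$, the independent trees $T_m,T'_{m'}$ are labelled by independent uniform injections into $[n]$. We consider only sizes of positive probability. We use the following facts.

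- **(F1)** The unconditioned tree has $m$ leaves with probability asymptotic to a positive constant times $m^{-3/2}$ [8, 10]. This probability is therefore at least $cm^{-3/2}$ whenever it is positive.
- **(F2)** There are $(2k-3)!!$ rooted binary trees on $[k]$. Rémy's algorithm, which inserts each new leaf into a uniform edge (including an extra edge above the root), generates $U_k$. The restriction of $U_n$ to a fixed label set is uniform. See [2].
- **(F3)** The expectation of a convex function of a hypergeometric variable is at most that for the corresponding binomial variable [6, Theorem 4].
- **(F4)** For independent uniform unrooted binary trees, the expected maximum agreement size is $\Omega(n^{0.4464})$ [7, Theorem 1.1].

## 2. Tools

Write $T_v$ for the *fringe subtree* consisting of $v$ and its descendants. A *region* $R$ is either the leaf set of some $T_v$, or the set of leaves in $T_v$ but not in $T_w$, where $w$ is a strict descendant of $v$. A tree with $m$ leaves has $O(m^2)$ regions. We write $|\cdot|$ for the number of leaves.

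The *piece* associated with $R$ is $T_v$ in the first case. In the second case it is $T_v$ with $T_w$ replaced by its leftmost leaf. The piece has at most $2|R|$ leaves, and it induces the same tree on $R$ as $T$ does.

A family of region pairs $(R_i,R_i')$ of $(T,T')$ is *matched* if:

- the $R_i$ are pairwise disjoint, and so are the $R'_i$;
- for every choice of leaves $\ell_i\in R_i$ and $\ell'_i\in R'_i$, the map $\ell_i\mapsto\ell_i'$ is an isomorphism of the induced trees.

This notion ignores labels and is preserved by shrinking the regions. If every pair shares a label, choosing one shared label per pair gives an agreement set. For a matched family of fringe subtrees $(F_i,F'_i)$, a union of agreement sets of the pairs is an agreement set, so
$$
\operatorname{mast}(T,T')\ge\sum_i\operatorname{mast}(F_i,F_i'). \tag{1}
$$

**Lemma 1 (cutting).** *Suppose all out-degrees are at most $\Delta$, $S$ is an agreement set, and $1\le L\le|S|$. Then there is a matched family of at least $|S|/(4\Delta L)$ region pairs, each sharing at least $L$ labels of $S$.*

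*Proof.* In $\tau=T|S=T'|S$, repeatedly choose a lowest vertex with at least $L$ unused leaves below it. Make these leaves a block, call the vertex its top, and declare the leaves used. Blocks have between $L$ and $\Delta L$ leaves, and fewer than $L$ leaves remain at the end. So there are at least $|S|/(2\Delta L)$ blocks.

The tops form a forest under ancestry. At least half of them have at most one child in this forest, and we keep those. A kept block is the leaf set of $\tau_x$ or of $\tau_x\setminus\tau_y$. Viewing $x,y$ as vertices of $T$ and of $T'$, through lowest common ancestors, gives regions $R_i,R_i'$ containing this block.

Every other kept region of $T$ lies inside $T_y$ or outside $T_x$. In particular the regions are disjoint. Now choose one leaf $\ell_j$ in each $R_j$. The induced tree is determined by its clusters, the nonempty sets $\{j:\ell_j\in T_z\}$. Moving $\ell_i$ within $R_i$ affects only vertices $z$ of $T_x\setminus T_y$. Their clusters are among $\{i\}$, $B$ and $B\cup\{i\}$, where $B=\{j:\ell_j\in T_y\}$ (empty if there is no $y$). Each of these sets, if nonempty, is a cluster for every choice of $\ell_i$.

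Thus the induced tree does not depend on the choice of leaves, and the same holds in $T'$. Choosing one label from each kept block shows that the two induced trees coincide. ∎

**Lemma 2 (pieces).** *If a property holds w.o.p. for $(T_j,T'_{j'})$, uniformly in $j,j'\le n$, then w.o.p. it holds for all pairs of pieces of $(T_m,T'_{m'})$, uniformly in $m,m'\le n$.*

*Proof.* The unconditioned probability of a plane tree $t$ is $W(t)=\prod_vp_{d(v)}$, where $d(v)$ is the out-degree. A tree with a specified piece $t$ decomposes into an outer tree with a marked leaf, the tree $t$, and possibly a tree attached at one leaf of $t$. Its weight is the product of the weights of these parts, divided by $p_0$ or $p_0^2$.

There are at most $n$ choices for each of the two leaves, and the weights of all trees sum to one. By (F1), the expected number of pieces of $T_m$ equal to $t$ is at most
$$Cn^4W(t)\le Cn^4\,\mathbb P(T_{|t|}=t).$$
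A specified piece is labelled by a uniform injection, so the comparison with $T_{|t|}$ also holds for labelled trees. Multiply the bounds for the two independent trees and sum over the pairs violating the property. ∎

A *$k$-sample* of a tree consists of $k$ distinct uniform leaves, given fresh labels $1,\dots,k$ in the order drawn. The tree they induce is the *sample tree*. Samples in different trees are independent, and samples are independent of the original labels.

**Lemma 3 (shared labels).** *W.o.p., for all regions $R,R'$ of $T_m,T'_{m'}$, the number $X$ of shared labels satisfies*
$$\lambda/2-\log^2n\le X\le2\lambda+\log^2n,\qquad \lambda=|R||R'|/n.$$
*The same holds for the labels of $k$-samples, with $\lambda=k|R||R'|/(mm')$.*

*Proof.* Condition on the unlabelled trees. Applying (F3), once in the first case and twice in the second, gives $\mathbb Ez^X\le e^{\lambda(z-1)}$ for $z>0$. Markov's inequality with $z=e^{\pm1}$ bounds each failure probability by $e^{-\log^2n}$. There are $O(n^4)$ pairs of regions. ∎

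A binary tree $b$ *resolves* $t$ if $t$ is obtained from $b$ by contracting internal edges. The number of contracted edges is $e(t)=\sum_{v\text{ internal}}(d(v)-2)$.

**Lemma 4 (sampling).** *Let $t_k$ be the $k$-sample tree of $T_m$, with $k\le m^{1/5}$. For every binary tree $b$ on $[k]$,*
$$
\mathbb E\big[2^{e(t_k)}\mathbf 1\{b\text{ resolves }t_k\}\big]\le Cm^3\,\mathbb P(U_k=b).
$$

*Proof.* Mark the leaves of the unconditioned tree independently with probability $\theta=k/m$. Let $s$ be the probability that some leaf is marked, and put $\sigma^2=P''(1)>0$. Then
$$
p_0\theta=P(1-s)-(1-s)=\tfrac12\sigma^2s^2+O(s^3),\qquad D:=1-P'(1-s)=\sigma^2s+O(s^2).
$$
For $s\in(0,1]$ these quantities are at least $cs^2$ and $cs$ respectively. In particular $s=O(\sqrt\theta)=O(k^{-2})$.

Let $w(t)$ be the probability that the marked leaves induce the plane tree $t$. Decomposing at the root gives $Dw(t)=p_0\theta$ if $t$ is a single leaf. If $t$ has root subtrees $t^1,\dots,t^d$, it gives
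$$Dw(t)=\frac{P^{(d)}(1-s)}{d!}\prod_iw(t^i).$$
Hence $w(t)=s\prod_vq_{d(v)}$, where
$$
q_0=\frac{p_0\theta}{sD},\qquad q_d=\frac{s^{d-1}P^{(d)}(1-s)}{d!\,D}\quad(d\ge2).
$$
Both $q_0$ and $q_2$ equal $\frac12+O(s)$. Cauchy's estimate gives $q_d\le(Cs)^{d-2}$ for $d\ge3$. Thus $d!\,q_d\le(C/k)^{d-2}$ for $3\le d\le k$.

Label the marked leaves in uniform random order. An unordered tree $t$ on $[k]$ has $\prod_v d(v)!$ plane orderings, so it arises with probability
$$
\frac{s\,q_0^k}{k!}\prod_{v\text{ internal}}d(v)!\,q_{d(v)}
\le\frac{C(C/k)^{e(t)}}{2^kk!}\le\frac{C(C/k)^{e(t)}}{(2k-3)!!}.
$$
The event that there are $m$ leaves and $k$ marks has probability at least $cm^{-3/2}/(m+1)$, because $k$ is a mode of $\mathrm{Bin}(m,k/m)$. Conditioning on this event gives the law of $t_k$. Finally, $b$ resolves at most $\binom kj$ trees with $e(t)=j$, and $\sum_j\binom kj(2C/k)^j=O(1)$. ∎

**Lemma 5 (regularity).** *W.o.p. all out-degrees of $T_m$ are at most $\log^2n$, and every region $R$ contains the leaf set of a fringe subtree with at least $|R|/\Lambda$ leaves.*

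*Proof.* The tree has fewer than $2m$ vertices. The degree bound follows from (F1) and the exponential tail of the first $2m$ offspring variables in a depth-first exploration.

For the second claim, by Lemma 2 it suffices to show the following w.o.p. for $2\le j\le n$: every leaf $w$ of $T_j$ is avoided by a fringe subtree with at least $j/\Lambda$ leaves. This is trivial if $j\le\Lambda$. Otherwise put $k=\lceil\log^2n\rceil\le j^{1/5}$.

Suppose the claim fails at $w$. The subtrees hanging off the path from the root to $w$, together with $\{w\}$, partition the leaves into sets of size less than $j/\Lambda$. With conditional probability at least $1-k^2/\Lambda\ge1/2$, a $k$-sample meets each set at most once. The sample tree is then resolved by a caterpillar, that is, a binary tree whose internal vertices form a descending path. There are $k!/2$ caterpillars on $[k]$. By Lemma 4, the failure probability is at most
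$$Cn^3k!/(2k-3)!!=O(n^3k^{3/2}2^{-k}).\qquad∎$$

**Lemma 6 (samples and geometry).** *Let $k\le\min(m,m')$, and let $Y_k$ be the maximum agreement size of the $k$-sample trees of $T_m,T'_{m'}$. W.o.p.:*

*(a) every matched family with all $|R_i||R_i'|\ge\Lambda mm'/k$ has at most $Y_k$ members;*

*(b) there is a matched family of at least $Y_k/\Lambda$ pairs of fringe subtrees with all $|F_i||F_i'|\ge mm'/(k\Lambda^2)$.*

*Proof.* In (a), each pair shares a sample label by Lemma 3.

In (b), if $Y_k\le\Lambda$, use the pair of whole trees. Otherwise apply Lemma 1 to the sample labels, with $\Delta=\log^2n$ and $L=2\log^2n$. This gives at least $Y_k/\Lambda$ matched region pairs. By Lemma 3, each has $|R_i||R'_i|\ge mm'/k$. Shrink the regions to fringe subtrees using Lemma 5. ∎

## 3. The exponent exists for uniform binary trees

Let $M_j=\operatorname{mast}(U_j,U_j')$ for independent uniform trees, with $M_0=0$. By (F2), $M_j$ is stochastically nondecreasing. Let $\mu(j)$ be the largest integer $x$ with $\mathbb P(M_j\ge x)\ge1/2$.

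### 3.1. A grid of independent problems

Fix an odd integer $d$. Start Rémy's algorithm with a uniform tree on $(d+1)/2$ auxiliary leaves. This tree has $d$ edges, counting the edge above the root. Insert the labels in $[j]$, and let $A_i$ be the set of labels in the part that grows from the $i$th initial edge. Deleting the auxiliary leaves gives $U_j$.

At each stage part $i$ has $2|A_i|+1$ edges, so the assignment of labels is a Pólya urn. Equivalently, labels are assigned independently with random probabilities $W_i=\xi_i/\sum_l\xi_l$, where the $\xi_i$ are independent squared standard Gaussians. Given the partition, the insertions within different parts are independent runs of Rémy's algorithm. So the trees $U_j|A_i$ are conditionally independent and uniform.

Do the same independently for $U_j'$. Let $X_{il}$ be the maximum agreement size on the *cell* $A_i\cap A_l'$. Given both partitions, cells in distinct rows and distinct columns have independent values $X_{il}$, distributed as $M_{|A_i\cap A'_l|}$.

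**Lemma 7 (amplification).** *If $d$ is odd, $k\ge1$ and $j\ge8d^3k$, then for every $x$,*
$$\mathbb P(M_j<x)\le C\exp\big(-cd\,\mathbb P(M_k\ge x)\big).$$

*Proof.* We have $\mathbb P(\xi_1\ge1)>0.3$. Outside an event of probability $Ce^{-cd}$, both $\sum\xi_i$ and $\sum\xi'_i$ are at most $2d$, and at least $d/20$ indices satisfy $\xi_i,\xi_i'\ge1$.

For such an index, $|A_i\cap A_i'|$ is conditionally binomial with mean at least $j/(4d^2)\ge2dk$. It is therefore at least $k$, except with probability $e^{-d/4}$. Now use $M_j\ge\max_iX_{ii}$ and conditional independence. ∎

Taking $d\sim\log^2n$ gives
$$
M_j\ge\mu(k)\quad\text{w.o.p., whenever }j\ge k\log^7n. \tag{2}
$$

### 3.2. Supermultiplicativity

We claim that for all large $n$,
$$
\mu(n)\ge\mu(k)\mu(\ell)/\Lambda\qquad\text{whenever }k\ell\Lambda^4\le n. \tag{3}
$$
Apply Lemma 6(b) to $U_n,U_n'$ with sample size $\lceil k\log^7n\rceil\le k\Lambda$. By (2), w.o.p. there are at least $\mu(k)/\Lambda$ matched fringe pairs with $|F_i||F_i'|/n\ge\ell\Lambda$. By Lemma 3, each pair shares at least $\ell\log^7n$ original labels.

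Consider the property "if the two trees share at least $\ell\log^7n$ labels, their maximum agreement size is at least $\mu(\ell)$". By (F2) and (2), it holds w.o.p. for independent uniform trees of any sizes up to $n$. By Lemma 2, it holds w.o.p. for all fringe pairs. Now (1) proves (3).

Put $f(y)=\log\mu(\lfloor e^y\rfloor)$. This function is nondecreasing and $0\le f(y)\le y$. For large $y$ and $0\le x\le y-45\log y$, (3) gives
$$f(y)\ge f(x)+f(y-x-45\log y)-45\log y.$$
For large $x$ and $x^2\le y\le x^4$, iteration gives
$$f(y)\ge\Big\lfloor\frac y{x+180\log x}\Big\rfloor\big(f(x)-180\log x\big),$$
and therefore
$$
\frac{f(y)}y\ge\frac{f(x)}x-C\frac{\log x}x. \tag{4}
$$
Any $y\ge x^2$ is reached from a point of $[x^2,x^4]$ by repeated squaring. The errors in (4) along this chain sum to $O((\log x)/x)$. So (4), with a larger $C$, holds for all $y\ge x^2$. It follows that $\liminf f(y)/y\ge\limsup f(x)/x$, and we may define
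$$\beta=\lim_{n\to\infty}\frac{\log\mu(n)}{\log n}.$$

### 3.3. Concentration

**Proposition 8.** *For every $\varepsilon>0$, w.o.p. $n^{\beta-\varepsilon}\le M_n\le n^{\beta+\varepsilon}$.*

*Proof.* The lower bound is (2) with $k=\lfloor n/\log^7n\rfloor$.

For the upper bound, fix $b>\beta$ and choose $a>0$ with $(1+6a)\beta<b$. For all large $n$,
$$\mathbb P(M_n\ge n^b)\le n^{-a}. \tag{5}$$
Otherwise Lemma 7 with $d\sim n^{2a}$ would give $\mu(8d^3n)\ge n^b$ for infinitely many $n$, contradicting the definition of $\beta$.

Fix $0<\gamma<a/3$, an odd $d\in[n^\gamma,n^\gamma+2]$, and $h=\lceil\log n\rceil$. Use the grid for $M_j$, where $n^\gamma\le j\le n$. Call a cell heavy if $X_{il}\ge n^b$. By (5), the probability that there are $h$ heavy cells in distinct rows and columns is at most $(d^2n^{-a})^h$. So w.o.p. there is no such family. The rows and columns of a maximal family then cover all heavy cells, using at most $2h$ lines.

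A subset of an agreement set is an agreement set. Hence w.o.p.
$$
M_j\le d^2n^b+2h\max_B\operatorname{mast}(U_j|B,U_j'|B), \tag{6}
$$
where $B$ ranges over the $2d$ sets $A_i,A_l'$. Given $B$, the corresponding term is distributed as $M_{|B|}$. Also, w.o.p. all $W_i,W_l'\le n^{-3\gamma/4}$. By a binomial tail bound, w.o.p. all $|B|\le jn^{-\gamma/2}$.

Induction using (6) now shows that for each fixed $i$, w.o.p.
$$M_j\le(3h)^id^2n^b\qquad\text{for }j\le\min(n,n^{i\gamma/2}),$$
the case $j<n^\gamma$ being trivial. Taking $i=\lceil2/\gamma\rceil$ gives $M_n\le n^{b+3\gamma}$ w.o.p. Both $b-\beta$ and $\gamma$ can be arbitrarily small. ∎

**Unrooted trees.** Root two uniform unrooted binary trees at the leaf labelled $x$, and remove that leaf. Unrooted agreement sets containing $x$ correspond exactly to agreement sets of the resulting rooted trees. So the unrooted maximum is one plus the maximum of $n$ variables, each distributed as $M_{n-1}$. Proposition 8 therefore holds for unrooted trees too, and (F4) gives $\beta\ge0.4464$.

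## 4. Universality

For trees $t,t'$ on $[k]$, with $b,b'$ ranging over their binary resolutions,
$$
\frac{\max_{b,b'}\operatorname{mast}(b,b')}{(e(t)+1)(e(t')+1)}\le\operatorname{mast}(t,t')\le\max_{b,b'}\operatorname{mast}(b,b'). \tag{7}
$$
For the right inequality, resolve a common subtree and extend this resolution to both trees. For the left one, delete from $b$ the edges whose contraction gives $t$. This leaves $e(t)+1$ components, and $b$ and $t$ induce the same tree on the labels in each component. Do the same for $b'$, and split an agreement set of $b,b'$ according to both partitions.

Fix a large integer $N$, and put $\eta=1/N$ and $k=\lfloor n^{\eta/5}\rfloor$. Suppose $m,m'\le n$ and $mm'\ge n^{1+\eta}$. Then $m,m'\ge n^\eta$, so Lemma 4 applies to both $k$-samples.

Summing Lemma 4 over $b$ shows that w.o.p. both sample trees have $e(\cdot)\le\log^2n$. The lemma also shows, for any set $\mathcal B$ of pairs of binary trees, that some pair of resolutions lies in $\mathcal B$ with probability at most $Cn^6\,\mathbb P((U_k,U'_k)\in\mathcal B)$. Since $k$ is a fixed power of $n$, Proposition 8 and (7) give
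$$
k^{\beta-\eta}\le Y_k\le k^{\beta+\eta}\quad\text{w.o.p.} \tag{8}
$$
We iterate this estimate through a bounded number of scales. Write $M(m,m')=\operatorname{mast}(T_m,T'_{m'})$.

**Lower bound.** We show that for each fixed $i\ge0$, w.o.p.
$$
M(m,m')\ge(k^{\beta-\eta}/\Lambda)^i\qquad\text{if }mm'\ge n^{1+\eta}(k\Lambda^2)^i. \tag{9}
$$
For $i=0$, the trees share a label by Lemma 3.

Assume (9) for $i$, and let $m,m'$ satisfy the size condition for $i+1$. Lemma 6(b) and (8) give at least $k^{\beta-\eta}/\Lambda$ matched fringe pairs, each satisfying the size condition for $i$. By Lemma 2, w.o.p. they all obey (9). Summing with (1) completes the induction.

Taking $m=m'=n$ and $i=5N-10$ gives, w.o.p.,
$$M(n,n)\ge n^{(1-2\eta)(\beta-\eta)-o(1)}.$$

**Upper bound.** Put $B_i=3n^\eta(\Lambda k^{\beta+\eta})^i$. We show that for each fixed $i\ge0$, w.o.p.
$$
M(m,m')\le B_i\qquad\text{if }mm'\le n^{1+\eta}\big(k/(4\Lambda)\big)^i. \tag{10}
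$$
For $i=0$, Lemma 3 bounds the number of shared labels by $B_0$.

Assume (10) for $i$, and let $m,m'$ satisfy the size condition for $i+1$. We may assume $mm'\ge n^{1+\eta}$. Work on the event that (8) and the conclusions of Lemmas 5 and 6 hold, and that all pairs of pieces obey (10) for $i$. By Lemma 2, this event holds w.o.p.

Suppose $M(m,m')>B_{i+1}$. Lemma 1 with $L=2B_i$ gives a matched family with more than
$$\Lambda k^{\beta+\eta}/(8\log^2n)>Y_k$$
members. By Lemma 6(a), one member has $|R||R'|<\Lambda mm'/k$. The sizes of its two pieces have product less than $4\Lambda mm'/k$, so they satisfy the size condition for $i$. But they have an agreement set of size at least $2B_i$, a contradiction.

Taking $m=m'=n$ and $i=5N$ gives $M(n,n)\le n^{\beta+2\eta+o(1)}$ w.o.p.

Since $\eta$ is arbitrarily small, it remains only to prove $\beta<0.499$.

## 5. The bound $\beta<0.499$

We work with independent uniform binary trees $U_n,U_n'$. For a matched family of fringe pairs $(F_i,F_i')$, put $u_i=|F_i|/n$ and $u_i'=|F_i'|/n$.

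**Proposition 9.** *Let $\vartheta=548.4/1099<0.499$. There are a constant $m_0$ and a tight sequence of random variables $V_n$ such that every matched family of fringe pairs with all $|F_i|,|F_i'|\ge m_0$ satisfies*
$$\sum_i(u_iu_i')^{\vartheta}\le V_n.$$

This finishes the proof of the Theorem. Indeed, apply Lemma 6(b) with $k=\lfloor\sqrt n\rfloor$. The resulting fringe subtrees have at least $n/(k\Lambda^2)\ge m_0$ leaves, so w.o.p. $Y_k\le\Lambda(k\Lambda^2)^{\vartheta}V_n$. Since $Y_k$ is distributed as $M_k$, Proposition 8 gives $\beta\le\vartheta$.

We prove Proposition 9 by combining a deterministic identity with two probabilistic estimates, using Hölder's inequality.

### 5.1. An identity for matched families

Give an edge from a vertex $v$ to its child $w$ the *angle* $\alpha\in(0,\pi/2)$ defined by $\cos^2\alpha=|T_w|/|T_v|$. Sibling edges have complementary angles. The product of the cosines along the path from the root to $F_i$ is $\sqrt{u_i}$.

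A nonempty matched family determines a binary tree $\tau$, with leaves indexed by $i$, embedded in both trees. On the paths to $F_i$ and $F_i'$, pair the edges that leave corresponding branch points of $\tau$. This pairing preserves order. Define
$$
\rho_i=\prod_{\text{pairs}}\cos(\alpha-\alpha')\prod_{\text{unpaired edges of both paths}}\cos\alpha .
$$
Then $\sqrt{u_iu_i'}/\rho_i$ is the product of $\cos\alpha\cos\alpha'/\cos(\alpha-\alpha')$ over the pairs. At each branch point of $\tau$, the two factors belonging to its children sum to one, because $\cos\alpha\cos\alpha'+\sin\alpha\sin\alpha'=\cos(\alpha-\alpha')$. Hence
$$
\sum_i\frac{\sqrt{u_iu_i'}}{\rho_i}=1. \tag{11}
$$

### 5.2. Three integrals

On $(0,\pi/2)$ let $\Pi(d\alpha)=d\alpha/\sin^2\alpha$. Put
$$r=1000,\qquad\alpha_0=\arctan\tfrac1{10}<0.1,\qquad\alpha_1=\arctan\tfrac17>0.141,$$
and define
$$
\begin{aligned}
g(\alpha)&=\max(1,\sqrt{50}\sin\alpha),\\
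\varphi(\alpha)&=g(\alpha)\,e^{-r(\alpha-\alpha_0)_+^2/2},\\
h(\alpha,\alpha')&=g(\alpha)g(\alpha')\,e^{-r(\alpha-\alpha')^2/2}\,\mathbf 1\{\alpha,\alpha'>\alpha_0\},\\
\psi(\alpha)&=(\cos\alpha)^{-1/15}g(\alpha)^{-1/48}.
\end{aligned}
$$
We have $g=1$ on $(0,\alpha_1]$. For $\alpha\ge\alpha_1$, concavity of $\log\sin$ gives $\log g(\alpha)\le7(\alpha-\alpha_1)\le500(\alpha-\alpha_0)^2$. Thus $\varphi\le1$.

Since $\cos x\le e^{-x^2/2}$ for $|x|\le\pi/2$,
$$
g(\alpha)\cos^r\alpha\le\varphi(\alpha),\qquad
g(\alpha)g(\alpha')\cos^r(\alpha-\alpha')\le\varphi(\alpha)\varphi(\alpha')+h(\alpha,\alpha'). \tag{12}
$$
For the second inequality, the term $h$ suffices when both angles exceed $\alpha_0$. If, say, $\alpha\le\alpha_0$, use $g(\alpha)=\varphi(\alpha)=1$ and $|\alpha-\alpha'|\ge(\alpha'-\alpha_0)_+$.

**Lemma 10.** *We have*
$$
\iint h\,d\Pi\,d\Pi<46,\qquad\int(1-\varphi)\,d\Pi>6.8,\qquad\int(\psi-1)\,d\Pi<0. \tag{13}
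$$

*Proof.* For the first integral, use $xy\le(x^2+y^2)/2$, integrate the Gaussian over $\mathbb R$, and substitute $z=\cot\alpha$:
$$
\iint h\,d\Pi\,d\Pi\le\sqrt{\frac{2\pi}r}\int_{\alpha_0}^{\pi/2}\frac{g(\alpha)^2}{\sin^4\alpha}\,d\alpha
=\sqrt{\frac{2\pi}r}\Big(\int_7^{10}(1+z^2)\,dz+350\Big).
$$
This equals $572\sqrt{2\pi/1000}<45.4$.

For the second, let $\xi\ge0$ satisfy $\mathbb P(\xi>x)=e^{-rx^2/2}$. Then $\mathbb E\xi=\sqrt{\pi/2000}<0.04<\alpha_1-\alpha_0$. The function $x\mapsto\cot\min(x,\pi/2)$ is convex, so Jensen's inequality gives
$$
\int\big(1-e^{-r(\alpha-\alpha_0)_+^2/2}\big)\,d\Pi=\mathbb E\cot\min(\alpha_0+\xi,\pi/2)\ge\cot\alpha_1=7.
$$
For $\alpha\ge\alpha_1$ we have $(g-1)/\sin^2\alpha=50(g-1)/g^2\le12.5$. Therefore
$$
\int(g-1)e^{-r(\alpha-\alpha_0)_+^2/2}\,d\Pi\le12.5\int_{0.04}^\infty e^{-500x^2}dx\le\frac{12.5\,e^{-0.8}}{40}<0.15.
$$
Subtracting gives $\int(1-\varphi)\,d\Pi>6.85$.

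For the third, note that $\psi-1\le((\cos\alpha)^{-1/15}-1)-(1-g^{-1/48})$. Integration by parts and $\cos\alpha\ge1-2\alpha/\pi$ give
$$
\int\big((\cos\alpha)^{-1/15}-1\big)\,d\Pi=\frac1{15}\int_0^{\pi/2}(\cos\alpha)^{-1/15}d\alpha\le\frac\pi{28}<0.1123.
$$
Another integration by parts gives
$$\int\log g\,d\Pi=\int_{\alpha_1}^{\pi/2}\cot^2\alpha\,d\alpha=7-\frac\pi2+\alpha_1>5.57.$$
Using $\log g<2$ and $1-e^{-x}\ge x(1-x/2)$, we get
$$\int(1-g^{-1/48})\,d\Pi\ge\frac{47}{48^2}\cdot5.57>0.1136.\qquad∎$$

### 5.3. The path to a uniform leaf

Follow the path from the root of $U_n$ to a uniform leaf. Let $N_0=n,N_1,\dots$ be the sizes of the successive fringe subtrees, and let $a_t$ be the angle of the step from $N_t$ to $N_{t+1}$.

Given their sizes, the two root subtrees of a uniform plane binary tree are independent and uniform. So $(N_t)$ is a Markov chain with transitions
$$
Q(m,j)=\frac jm\cdot\frac{2c_jc_{m-j}}{c_m}\quad(1\le j<m),\qquad c_j=\frac{4^{-j}}j\binom{2j-2}{j-1}\sim\frac{j^{-3/2}}{4\sqrt\pi}.
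$$
Let $\Pi_m$ be $\sqrt{\pi m}$ times the law of the angle of a step from $m$. With $x=j/m$,
$$\sqrt{\pi m}\,Q(m,j)\sim\frac1{2m}x^{-1/2}(1-x)^{-3/2},$$
uniformly for $x$ in compact subsets of $(0,1)$. For all $j$, the left side is at most a constant times the right side. The substitution $x=\cos^2\alpha$ turns $\frac12x^{-1/2}(1-x)^{-3/2}dx$ into $\Pi$.

Put $\omega(x)=(1-x)x^{-1/30}$. The functions $1-\varphi$ and $|\psi-1|$ are $O(\omega(x))$, and $h=O(\omega(x)\omega(x'))$. All are continuous except at $\alpha=\alpha_0$ or $\alpha'=\alpha_0$. These bounds make the endpoint contributions to the Riemann sums uniformly small, so the three integrals against $\Pi_m,\Pi_{m'}$ converge to those in (13).

Fix $m_0\ge2$ such that (13) holds with $\Pi_m,\Pi_{m'}$ in place of $\Pi$ whenever $m,m'\ge m_0$. Let $\zeta$ be the first $t$ with $N_t<m_0$. Use primes for the independent chain in $U_n'$.

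For a family as in Proposition 9, let $G_i$ and $G_i'$ be the products of $g$ along the paths to $F_i$ and $F_i'$.

### 5.4. An estimate for one tree

By the third inequality in (13), $\prod_{s<t\wedge\zeta}\psi(a_s)$ is a nonnegative supermartingale starting at 1. Its supremum $\Psi$ satisfies $\mathbb P(\Psi\ge x)\le1/x$. Hence the variable
$$J=\mathbb E[\Psi^{48/49}\mid U_n]$$
has mean at most 49.

If the uniform leaf lies in $F_i$, then $\Psi\ge u_i^{-1/30}G_i^{-1/48}$. Given the tree, these events are disjoint and have probabilities $u_i$. So, simultaneously for all families as in Proposition 9,
$$
\sum_iu_i\big(u_i^{-8/5}/G_i\big)^{1/49}\le J. \tag{14}
$$
The same holds in $U_n'$ with a variable $J'$.

### 5.5. An estimate for two trees

We sum over all order-preserving pairings of steps of the two chains. Put $Z_0=1$, and for $j\ge1$ put
$$
Z_j=\sum_{\substack{0\le t_1<\dots<t_j<\zeta\\0\le t'_1<\dots<t'_j<\zeta'}}\ \prod_{l=1}^jh(a_{t_l},a'_{t'_l})\prod_{\substack{s<t_j\\s\notin\{t_1,\dots,t_j\}}}\varphi(a_s)\prod_{\substack{s<t'_j\\s\notin\{t'_1,\dots,t'_j\}}}\varphi(a'_s).
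$$
Telescoping gives $\sum_{t<\zeta}(1-\varphi(a_t))\prod_{s<t}\varphi(a_s)\le1$. Take expectations and use the second inequality in (13). For every starting size,
$$
\mathbb E\sum_{t<\zeta}\frac1{\sqrt{\pi N_t}}\prod_{s<t}\varphi(a_s)\le\frac1{6.8}. \tag{15}
$$
Given the two chains up to times $t<\zeta$ and $t'<\zeta'$, the first inequality in (13) bounds the conditional mean of $h(a_t,a'_{t'})$ by
$$46\,(\pi N_t)^{-1/2}(\pi N'_{t'})^{-1/2}.$$

Let $z_j$ be the supremum of $\mathbb EZ_j$ over all pairs of starting sizes. Sum over $(t_1,t_1')$, apply the Markov property at times $t_1+1$ and $t'_1+1$, and use independence and (15). This gives
$$z_j\le\frac{46}{6.8^2}\,z_{j-1}=\frac{46}{46.24}\,z_{j-1}.$$
Thus $Z=\sum_jZ_j$ has mean bounded uniformly in $n$, and so does $K=\mathbb E[Z\mid U_n,U_n']$.

Suppose the two uniform leaves lie in $F_i$ and $F_i'$. Bound $G_iG_i'\rho_i^r$ factor by factor using (12), and expand the product of the terms $\varphi\varphi+h$. In each resulting term, discard from each path the factors $\varphi\le1$ that come after the last factor $h$ (all of them, if there is no factor $h$). What remains are distinct terms of $Z$. Therefore $G_iG_i'\rho_i^r\le Z$.

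Given the trees, these events are disjoint and have probabilities $u_iu_i'$. So, simultaneously for all families as in Proposition 9,
$$
\sum_iu_iu_i'\,G_iG_i'\,\rho_i^{1000}\le K. \tag{16}
$$

### 5.6. Proof of Proposition 9

Raise the $i$th summands of (11), (16), (14) and the primed version of (14) to the powers $1000$, $1$, $49$ and $49$, and multiply them. The factors $\rho_i,G_i,G_i'$ cancel, leaving
$$(u_iu_i')^{500+1+49-8/5}=(u_iu_i')^{548.4}.$$
The four powers sum to $1099$. Hölder's inequality gives
$$
\sum_i(u_iu_i')^{548.4/1099}\le\big(KJ^{49}J'^{\,49}\big)^{1/1099}=:V_n.
$$
The variables $K,J,J'$ do not depend on the family and have bounded means, so $(V_n)$ is tight. This proves Proposition 9 and the Theorem. ∎
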